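\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\G}{\Gamma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\calG}{\mathcal G}
\newcommand{\calK}{\mathcal K}
\newcommand{\calL}{\mathcal L}
\newcommand{\calP}{\mathcal P}
\newcommand{\one}{\mathbf 1}
\newcommand{\bt}{\mathbf t}
\DeclareMathOperator{\Cay}{Cay}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\len}{len}

\title[Rational growth in all generating sets]{Rational growth in all generating sets for relatively hyperbolic and right-angled Artin groups}
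\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A group is pan-rational if its growth series is rational for every finite generating set. We prove that groups hyperbolic relative to virtually abelian subgroups are pan-rational. This includes limit groups and the fundamental groups of finite-volume real hyperbolic manifolds. We then classify the pan-rational right-angled Artin groups: they are exactly the free products of free abelian groups. We also find a generating set of a right-angled Artin group whose exponential growth rate is transcendental.

Rationality comes from an automaton that reads one fixed normal form while recording the word lengths for arbitrary other generating sets. This adapts the simultaneous encoding used by Cantrell and Reyes to compare two cubulations. Our automaton has finitely many states but an infinite alphabet, and its transitions are definable in Presburger arithmetic.
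\end{abstract}

\maketitle

\section{Introduction}

This paper is about how the growth of a group depends on its generators. All generating sets are finite and symmetric. If $S$ generates $\G$, with word length $|\cdot|_S$, the \emph{growth series} is
\[
\calG_S(t)=\sum_{g\in\G}t^{|g|_S},
\]
and the \emph{growth rate} is the reciprocal of its radius of convergence. Many groups have a preferred generating set for which $\calG_S$ is a rational function. Examples are Coxeter groups and right-angled Artin groups; see \cite{chiswell} and the survey \cite{GH}. Stoll \cite{stoll} discovered that rationality can depend on the generators: the five-dimensional Heisenberg group has both rational and transcendental growth series. This motivates the following notion, named by Duchin and Shapiro \cite{DS}.

\begin{definition}
A finitely generated group is \emph{pan-rational} if $\calG_S\in\Q(t)$ for each of its generating sets $S$.
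\end{definition}

The problem of determining the pan-rational groups goes back to the 1980s, when Cannon and Gromov proved this property for hyperbolic groups \cite{cannon,gromov} and Benson proved it for virtually abelian groups \cite{benson}. The three-dimensional Heisenberg group was added three decades later \cite{DS}. To our knowledge these were the only known examples. We solve the problem for two families that lie between hyperbolic and abelian groups.

\subsection{Relatively hyperbolic groups}

Neumann and Shapiro \cite{NS1} proved that a geometrically finite group of isometries of real hyperbolic space has \emph{some} generating set with rational growth. Antol\'in and Ciobanu \cite{AC} extended this to all groups hyperbolic relative to virtually abelian subgroups. Both papers choose generators for which the geodesic words form a regular language. That method cannot reach all generating sets: even in a virtually abelian group, there may be no regular language of geodesics representing every element \cite{NS2}. Our first theorem removes the restriction on the generators.

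\begin{theorem}\label{thm.rh}
Let $\G$ be a finitely generated group that is hyperbolic relative to virtually abelian subgroups. Then $\G$ is pan-rational. More generally, for any generating sets $S_1,\dots,S_k$ of $\G$, the series
\[
\sum_{g\in\G}t_1^{|g|_{S_1}}\cdots t_k^{|g|_{S_k}}
\]
belongs to $\Q(t_1,\dots,t_k)$.
\end{theorem}

The theorem applies to fundamental groups of finite-volume real hyperbolic manifolds, and in particular to hyperbolic knot groups. It also applies to $\mathrm{CAT}(0)$ groups with isolated flats \cite{HK} and to limit groups \cite{dahmani}. Together with work of Fujiwara and Sela \cite{FS}, it has an arithmetic consequence.

\begin{corollary}\label{cor.rates}
Every growth rate of a group as in Theorem \ref{thm.rh} is an algebraic integer. So is every real accumulation point of the set of growth rates of the free group $F_r$, for $r\geq2$.
\end{corollary}

The proof follows an idea of Cantrell and Reyes \cite{CR}, who build on the combable functions of Calegari and Fujiwara \cite{CF}. To compare two cubulations, they take a regular language of geodesics for the first and refine its automaton until lengths in the second become sums of weights along edges. No regular language is needed for the second metric, and this is the feature we exploit. In our setting the language comes from the relative Cayley graph, and the second metric is an arbitrary word metric. Proposition \ref{prop.automaton} provides an automaton with these properties:
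\begin{itemize}
\item It has finitely many states, and it reads each peripheral element as a single letter.
\item It accepts exactly one relative geodesic for each element of $\G$.
\item The lengths $|g|_{S_1},\dots,|g|_{S_k}$ are sums of weights, each depending only on the current state and letter.
\item Both the transitions and the weights are definable in Presburger arithmetic.
\end{itemize}
Automata with the first two properties appear in the work of Dussaule \cite{dussaule}. The last two properties make the transfer matrix rational.

\subsection{Right-angled Artin groups}

Our second theorem is a complete classification.

\begin{theorem}\label{thm.raag}
For a finitely generated right-angled Artin group $A$, the following are equivalent:
\begin{enumerate}
\item $A$ is pan-rational;
\item $A$ is a free product of free abelian groups;
\item $A$ has no subgroup isomorphic to $F_2\times\Z$.
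\end{enumerate}
\end{theorem}

Thus pan-rationality is not preserved by direct products, and it can fail for biautomatic and $\mathrm{CAT}(0)$ groups. Stoll's nilpotent examples are neither automatic nor $\mathrm{CAT}(0)$.

For $F_2\times\Z$ we compute an irrational growth series explicitly in Proposition \ref{prop.product}. This series remains irrational modulo $3$. A congruence then transfers the irrationality to every right-angled Artin group that fails (2).

\subsection{Special groups and growth rates}

After adding a free factor, the same dichotomy holds in much larger classes.

\begin{theorem}\label{thm.special}
Let $\G$ be a virtually compact special group or a finitely generated Coxeter group. Then $\G*F_3$ is pan-rational if and only if $\G$ has no subgroup isomorphic to $F_2\times\Z$.
\end{theorem}

The proof uses a generating set of $\G*F_3$ whose growth series detects the elements of $\G$ on which two given lengths are both optimal. The same construction gives the following examples.

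\begin{theorem}\label{thm.transcendental}
The right-angled Artin group $(F_2\times\Z^2)*F_3$ has a generating set with transcendental growth rate. The right-angled Artin group $(F_2\times\Z)*F_3$ has a generating set whose growth series is algebraic of degree two over $\Q(t)$.
\end{theorem}

We know of no earlier automatic group with a transcendental growth rate. Irrational algebraic growth series were found by Parry \cite{parry} for certain wreath products, which are not finitely presented.

\begin{remark}
We do not know whether the factor $F_3$ can always be removed from Theorem \ref{thm.special}. Our results also leave open whether every automatic group has at least one generating set with rational growth.
\end{remark}

\subsection*{Organization}
Section \ref{sec.prelim} collects background on definable sets, relative hyperbolicity, automata and trees of graphs. The automaton is built in Section \ref{sec.automaton}. In Section \ref{sec.irrational} we compute the growth series behind the negative results. The main theorems are deduced in Section \ref{sec.proofs}.

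\section{Preliminaries}\label{sec.prelim}

\subsection{Definable sets}

A subset of $\Z^n$ is \emph{definable} if it is given by a first-order formula in $(\Z,0,1,+,<)$. A function is definable if its graph is. By \cite{ES,GS}, the following are equivalent for $E\subset\Z^n$:
\begin{itemize}
\item $E$ is definable.
\item There is a finite directed graph with edges labeled in $\Z^n$ such that $E$ is the set of sums of labels along the paths between two given vertices.
\item $E$ is a finite disjoint union of sets $\{v_0+n_1v_1+\dots+n_mv_m: n_i\in\Z_{\geq0}\}$, each with linearly independent \emph{periods} $v_1,\dots,v_m$.
\end{itemize}
We write $\|\cdot\|$ for the $\ell^1$ norm, and $\bt^f=t_1^{f_1}\cdots t_k^{f_k}$ for $f\in\Z^k$.

\begin{lemma}\label{lem.sum}
Let $E\subset\Z^n$ and $f:E\to\Z^k$ be definable. Suppose there are $c,C>0$ such that every coordinate of $f(p)$ is at least $c\|p\|-C$. Then $\sum_{p\in E}\bt^{f(p)}$ converges on $(0,1)^k$ to an element of $\Q(t_1,\dots,t_k)$.
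\end{lemma}

\begin{proof}
Decompose the graph of $f$ as in the third condition. Consider a piece with base point $(p^{(0)},f^{(0)})$ and periods $(p^{(i)},f^{(i)})$. Each period has $p^{(i)}\neq0$, because $f$ is a function. The lower bound on $f$ then makes all coordinates of $f^{(i)}$ positive. So the piece contributes $\bt^{f^{(0)}}\prod_{i\geq1}(1-\bt^{f^{(i)}})^{-1}$.
\end{proof}

\subsection{Relatively hyperbolic groups}\label{subsec.rh}

Let $\G$ be generated by $S$ and hyperbolic relative to a finite family $\calP$ of virtually abelian subgroups. These subgroups are finitely generated \cite{osin}. Consider the alphabet
\[
\A=S\sqcup\bigsqcup_{P\in\calP}(P\smallsetminus\{1\}).
\]
Geodesics of $\Cay(\G,\A)$, and the words labeling them, are called \emph{relative geodesics}. We write $\len(w)$ for the number of letters of a word $w$, and we also use $w$ for the element it represents.

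A \emph{$P$-edge} is an edge labeled by a letter from the copy of $P\smallsetminus\{1\}$. Its endpoints lie in one left coset of $P$. We call a path \emph{isolated} if, for each $P\in\calP$, no two of its $P$-edges lie in the same coset of $P$. In the terminology of \cite{osin}, such a path has no backtracking and all its vertices are phase vertices.

We use four standard facts. Here $S_*$ is any generating set of $\G$, and the constants may depend on it.
\begin{enumerate}
\item[(R1)] There is $K$ such that every label $p$ of an isolated closed path of length $n$ satisfies $|p|_S\leq Kn$. This is \cite[Lem.~2.27]{osin} together with the linear relative isoperimetric inequality.
\item[(R2)] There is $K$ such that each vertex of an isolated $(1,2)$-quasigeodesic in $\Cay(\G,\A)$ is within $d_S$-distance $K$ of a vertex of any relative geodesic with the same endpoints \cite[Prop.~3.15]{osin}.
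\item[(R3)] There is $K$ such that each vertex of a relative geodesic is within $d_{S_*}$-distance $K$ of a vertex of any $S_*$-geodesic with the same endpoints \cite[Lem.~8.8]{hruska}.
\item[(R4)] For each $K$ there is $K'$ such that an $S_*$-geodesic with endpoints in the $K$-neighborhood of some $P\in\calP$ stays in the $K'$-neighborhood of $P$ \cite[Lem.~4.15]{DrS}.
\end{enumerate}

Each $P\in\calP$ is a finite union of cosets of a normal subgroup isomorphic to some $\Z^r$. Choosing coset representatives, we identify $P$ with a definable set on which multiplication is definable. In this way $\A$ becomes a definable subset of some $\Z^n$. We order $\A$ by norm, breaking ties lexicographically. This is a definable well-order.

Words over $\A$ are ordered first by length and then lexicographically. Let $\calL$ be the set of words that are least among those representing the same element. Then $\calL$ consists of relative geodesics, is closed under taking subwords, and maps bijectively onto $\G$.

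\subsection{Definable automata}

A \emph{definable automaton} is a finite directed graph with sets of initial and final states, in which each edge $e$ carries a non-empty definable set $E_e\subset\A$. A path $e_1\cdots e_n$ \emph{reads} the word $p_1\cdots p_n$ if $p_i\in E_{e_i}$ for all $i$. A word is \emph{accepted} if it is read by a path from an initial state to a final state. The automaton is \emph{deterministic} if it has one initial state and the edges leaving each state carry disjoint sets.

Finitely many sets $E_e$ generate a finite partition of $\A$ into definable classes. Treating these classes as letters gives ordinary finite-state automata. Hence every definable automaton can be made deterministic, and the accepted languages are closed under Boolean operations and concatenation.

\subsection{Trees of graphs}\label{subsec.trees}

Now let $P$ be any finitely generated group. Let $Y$ be a connected, locally finite graph with vertex set $P\times\{0,\dots,k\}$, invariant under left multiplication by $P$. Fix a basis $w_1,\dots,w_k$ of $F_k$, put $w_0=1$, and define
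\[
S_Y=\{w_i^{-1}pw_j:(1,i)\text{ is adjacent to }(p,j)\}\subset P*F_k.
\]
For each coset $gP$, the map $(p,i)\mapsto gpw_i$ embeds $Y$ in $\Cay(P*F_k,S_Y)$. We call its image a \emph{block}. Each edge lies in one block, and each vertex lies in $k+1$ blocks, one for each value of $i$. The incidence graph of vertices and blocks is the Bass--Serre tree of the graph of groups with vertex groups $P$ and $\{1\}$ joined by $k+1$ edges. So $S_Y$ generates $P*F_k$, and its Cayley graph is a tree of blocks glued at cut vertices.

A \emph{crossing} is a triple $(i,p,j)$. Its \emph{length} is $d_Y((1,i),(p,j))$, and it is \emph{trivial} if its length is zero. By the tree structure, each $g\in P*F_k$ has a unique expression
\[
g=(w_{i_1}^{-1}p_1w_{j_1})\cdots(w_{i_n}^{-1}p_nw_{j_n})
\]
with non-trivial crossings $(i_l,p_l,j_l)$ and $j_l\neq i_{l+1}$. Moreover, $|g|_{S_Y}$ is the sum of their lengths.

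The next lemma extends the usual formula for free products. It is also a form of the additivity of graph magnitude at cut vertices \cite{leinster}. We write $\one$ for the column vector of ones.

\begin{lemma}\label{lem.tree}
Give each crossing of length $m$ a weight in $t^m\Z[s,t]$, with weight $1$ for trivial crossings. Give each element of $P*F_k$ the product of the weights of its crossings. Let $M_{ij}$ be the total weight of the crossings $(i,p,j)$, $p\in P$, and let $Z$ be the total weight of $P*F_k$. Then, as formal power series in $t$,
\[
1/Z=\one^{\top}M^{-1}\one-k.
\]
\end{lemma}

\begin{proof}
Let $Z_j$ be the total weight of the identity and the elements with $i_1\neq j$. Fix $i$. Every element is uniquely a possibly trivial crossing $(i,p,j)$ followed by an element counted by $Z_j$. Hence $Z=\sum_jM_{ij}Z_j$ for each $i$. Since $M\equiv I\pmod t$, this gives $\sum_jZ_j=Z\,\one^\top M^{-1}\one$. Sorting the non-trivial elements by $i_1$ gives $\sum_j(Z-Z_j)=Z-1$. The two identities imply the lemma.
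\end{proof}

\section{Encoding word metrics via definable automata}\label{sec.automaton}

In this section $\G,S,\calP,\A$ and $\calL$ are as in Section \ref{subsec.rh}. Our goal is the following.

\begin{proposition}\label{prop.automaton}
Let $S_1,\dots,S_k$ be generating sets of $\G$. Then $\calL$ is the language accepted by a deterministic definable automaton in which every state is final and can be reached from the initial state. The automaton can be chosen with definable functions $\psi_e:E_e\to\Z^k$ satisfying the following.
\begin{enumerate}
\item If $e_1\cdots e_n$ starts at the initial state and reads $w=p_1\cdots p_n$, then
\[
\psi_{e_1}(p_1)+\dots+\psi_{e_n}(p_n)=(|w|_{S_1},\dots,|w|_{S_k}).
\]
\item There are $c,C>0$ such that every coordinate of $\psi_e(p)$ is at least $c\|p\|-C$.
\end{enumerate}
\end{proposition}

\subsection{Two definability results}

We first show that equations of a fixed length can be used as transition rules.

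\begin{lemma}\label{lem.equations}
For each $n$, the set $\{(p_1,\dots,p_n)\in\A^n:p_1\cdots p_n=1\text{ in }\G\}$ is definable.
\end{lemma}

\begin{proof}
We argue by induction on $n$. By (R1), only finitely many solutions label isolated paths. For any other solution there are $P\in\calP$ and $i<j$ such that $p_i,p_j$ label $P$-edges in the same coset. For fixed $P,i,j$, these solutions are the tuples in which $p_i,p_j$ are letters from $P$ and there exist $q,q'\in P$ with
\[
p_{i+1}\cdots p_{j-1}q^{-1}=1,\qquad q'=p_iqp_j,\qquad p_1\cdots p_{i-1}q'p_{j+1}\cdots p_n=1.
\]
The middle equation takes place in $P$, so it is definable. The other two have fewer than $n$ letters, where $q$ or $q'$ is omitted when trivial. They are definable by induction.
\end{proof}

Fixed elements of $\G$ are words in $S$, so the lemma also covers equations with constants.

The next lemma rests on the fact that distances in a periodic graph are definable; compare \cite{benson,kopczynski}.

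\begin{lemma}\label{lem.length}
Let $S_*$ be a generating set and let $x,y\in\G$. Then $p\mapsto|xpy|_{S_*}$ is a definable function on $\A$. Moreover, $|p|_{S_*}\geq c\|p\|-C$ for some $c,C>0$.
\end{lemma}

\begin{proof}
It suffices to consider $p$ in a single $P\in\calP$. By (R4), all $S_*$-geodesics from $x^{-1}$ to a point of $Py$ lie in the subgraph $X$ spanned by a bounded neighborhood of $P$. The finite-index subgroup $\Z^r<P$ acts freely on the vertices of $X$, with finitely many orbits. Let $v_1,\dots,v_m$ represent these orbits.

For each edge of $X$ from $v_i$ to $uv_j$, with $u\in\Z^r$, draw an arrow from $i$ to $j$ labeled $(u,1)\in\Z^{r+1}$. The sums of labels along directed paths from $i$ to $j$ are exactly the pairs $(u,n)$ for which $X$ contains a path of length $n$ from $v_i$ to $uv_j$. This set of pairs is therefore definable. So is the function that assigns to $u$ the least such $n$.

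On each coset of $\Z^r$ in $P$, the function $p\mapsto d_X(x^{-1},py)=|xpy|_{S_*}$ is a translate of one of these functions. This proves definability. There are finitely many labels, so $\|u\|\leq C'n$ for all the pairs above. Taking $x=y=1$ gives the lower bound.
\end{proof}

\subsection{The language of normal forms}

We call a non-empty word $p_1\cdots p_n$ \emph{almost geodesic} if $p_1\cdots p_{n-1}$ is a relative geodesic and, when $n\geq2$, the last two letters do not come from the same $P\in\calP$.

\begin{lemma}\label{lem.fellow}
For each generating set $S_*$ there is an integer $R$ with the following property. Let $w=p_1\cdots p_n$ and $u$ be words representing the same element. Assume one of the following:
\begin{enumerate}
\item[(a)] $w$ is a relative geodesic and $u$ is an $S_*$-geodesic;
\item[(b)] $S_*=S$, $w$ is almost geodesic, and $u$ is a relative geodesic.
\end{enumerate}
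Then $u$ is a concatenation $u_1\cdots u_n$ of possibly empty words such that
\[
d_{S_*}(p_1\cdots p_i,u_1\cdots u_i)\leq R\quad\text{for all }i.
\]
\end{lemma}

\begin{proof}
Put $g_i=p_1\cdots p_i$, and let $u(\tau)$ be the prefix of $u$ of length $\tau$.

An almost geodesic word labels a $(1,2)$-quasigeodesic, and this path is isolated. Indeed, suppose that $p_i$ and $p_j$, with $i<j$, label $P$-edges in the same coset. Then $g_{i-1},g_{j-1},g_j$ are pairwise at relative distance at most $1$. Since $p_1\cdots p_{n-1}$ is geodesic, this forces $j=n$ and $i=n-1$, which is excluded.

From now on we measure distances with $d=d_{S_*}$ and write $|g|=d(1,g)$. Take $K$ large enough for (R2) and (R3). In both cases there are times $\tau_i$ with $d(g_i,u(\tau_i))\leq K$. We choose $\tau_0=0$ and $\tau_n=\len(u)$. It remains to make these times monotone.

If $h$ precedes $h'$ on a relative geodesic starting at $1$, then (R3) gives
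\begin{equation}\label{eq.additive}
|h|+d(h,h')\leq|h'|+2K.
\end{equation}
In particular $|u(\tau)|\leq|u(\tau')|+2K$ whenever $\tau\leq\tau'$. In case (a) this last inequality is immediate.

Suppose that $i<j$ and $\tau_i>\tau_j$. Then $j<n$ and $|g_j|\leq|g_i|+4K$. Applying \eqref{eq.additive} to $g_i$ and $g_j$ gives $d(g_i,g_j)\leq6K$, and so $d(g_j,u(\tau_i))\leq7K$. We can therefore cut $u$ at the times $\max_{i\leq j}\tau_i$, and any $R\geq7K$ works.
\end{proof}

\begin{lemma}\label{lem.language}
The language $\calL$ is accepted by a definable automaton.
\end{lemma}

\begin{proof}
Let $R$ be given by Lemma \ref{lem.fellow} for $S_*=S$, and let $B$ be the $d_S$-ball of radius $R$ about $1$. Define $\calK$ to be the set of non-empty words $p_1\cdots p_n$ for which there is a word $u=u_1\cdots u_n$ over $\A$ such that:
\begin{itemize}
\item $x_i:=(p_1\cdots p_i)^{-1}u_1\cdots u_i$ lies in $B$ for all $i$, and $x_n=1$;
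\item $\delta_i:=\len(u_1\cdots u_i)-i$ satisfies $|\delta_i|\leq R+2$ for all $i$;
\item either $\delta_n<0$, or $\delta_n=0$ and the first letter of $u$ precedes $p_1$.
\end{itemize}

We claim that a definable automaton accepts $\calK$. Its states record $(x_i,\delta_i)$, starting from $(1,0)$. On reading $p$, it may move from $(x,\delta)$ to $(x',\delta')$ if some word of length $\delta'-\delta+1$ represents $x^{-1}px'$. This condition is definable by Lemma \ref{lem.equations}. The states also record the result of comparing first letters, and this comparison is made at the first non-empty $u_i$. If $i=1$, it is one more definable condition on that transition. If $i>1$, then $p_1$ represents $x_1^{-1}\in B$. So $p_1$ is one of finitely many letters, and it can be stored until it is needed. This proves the claim.

By the closure properties of definable automata, it now suffices to prove the following: a word lies outside $\calL$ if and only if it contains a subword in $\calK$ or two consecutive letters from the same $P$.

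Either kind of subword can be replaced by a smaller word with the same value, which gives one direction. Conversely, take a word outside $\calL$ and a shortest subword $w=p_1\cdots p_n$ outside $\calL$. We may assume that its last two letters do not come from the same $P$. Then $w$ is almost geodesic.

Let $u\in\calL$ represent the same element as $w$, and cut $u$ using Lemma \ref{lem.fellow}(b). The element $p_1\cdots p_i$ has relative length between $i-2$ and $i$, and $u$ is a relative geodesic. Hence $|\delta_i|\leq R+2$. Clearly $\delta_n\leq0$. If $\delta_n=0$, then $u$ and $w$ have different first letters, because $p_2\cdots p_n\in\calL$. Thus $w\in\calK$.
\end{proof}

\subsection{Recording the word lengths}

\begin{proof}[Proof of Proposition \ref{prop.automaton}]
Fix $S_*\in\{S_1,\dots,S_k\}$ and write $|\cdot|=|\cdot|_{S_*}$. Let $R$ be given by Lemma \ref{lem.fellow}, and put $B=\{x\in\G:|x|\leq R\}$. For each word $w$ over $\A$, define $\Delta_w:B\to\Z$ recursively by
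\[
\Delta_\varnothing(y)=|y|,\qquad\Delta_{wp}(y)=\min_{x\in B}\bigl(\Delta_w(x)+|x^{-1}py|\bigr).
\]
The triangle inequality gives $\Delta_w(y)\geq|wy|$ and $|\Delta_w(y)-\Delta_w(1)|\leq R$.

If $w=p_1\cdots p_n$ is a relative geodesic, then
\begin{equation}\label{eq.exact}
\Delta_w(1)=|w|.
\end{equation}
To see this, cut an $S_*$-geodesic $u$ for $w$ using Lemma \ref{lem.fellow}(a). The elements $x_i=(p_1\cdots p_i)^{-1}u_1\cdots u_i$ lie in $B$, and $x_0=x_n=1$. Therefore
\[
\Delta_w(1)\leq\sum_i|x_{i-1}^{-1}p_ix_i|=\sum_i\len(u_i)=|w|.
\]

The normalized functions $\theta_w=\Delta_w-\Delta_w(1)$ range over a finite set $\Theta$. For $\theta\in\Theta$ and $p\in\A$, put
\[
\psi(\theta,p)=\min_{x\in B}\bigl(\theta(x)+|x^{-1}p|\bigr).
\]
Then
\[
\Delta_{wp}(1)-\Delta_w(1)=\psi(\theta_w,p),\qquad
\theta_{wp}(y)=\min_{x\in B}\bigl(\theta_w(x)+|x^{-1}py|\bigr)-\psi(\theta_w,p).
\]
For fixed $\theta_w$, both expressions are definable functions of $p$, by Lemma \ref{lem.length}. So $\Theta$ is the state set of a deterministic definable automaton. By \eqref{eq.exact}, its weights $\psi$ add up to $|w|$ along every relative geodesic $w$. They also satisfy $\psi(\theta,p)\geq|p|-2R$, which gives (2) by Lemma \ref{lem.length}.

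Take the product of these $k$ automata with a deterministic automaton for $\calL$, given by Lemma \ref{lem.language}. Since $\calL$ is closed under prefixes, we may delete the non-final states, and then the unreachable ones.
\end{proof}

\section{Irrational growth series}\label{sec.irrational}

\subsection{The group $F_2\times\Z$}

Write $F_2\times\Z=\langle a,b\rangle\times\langle z\rangle$, and put $c=b^{-1}ab$.

\begin{proposition}\label{prop.product}
Let $T=\{a,b,z,c,cz,cz^{-1}\}^{\pm1}$ and $D=1-4t-t^2$. Then
\begin{equation}\label{eq.product}
\calG_T(t)=\frac{(1+t)^3}{(1-t)D}+\frac{4t(1+2t)}{D^2}+\frac{4t^2(1-t)}{D}\sum_{k\geq3}\frac{t^k}{D+4t^{k+1}}.
\end{equation}
The reduction of $\calG_T$ modulo $3$ does not belong to $\mathbb F_3(t)$.
\end{proposition}

We need a function field version of Borwein's irrationality theorem \cite{borwein}. The proof follows his Pad\'e approximation method. For a non-zero rational function, $\ord$ denotes the order of vanishing at $t=0$, and $\deg$ denotes the degree of the numerator minus that of the denominator.

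\begin{lemma}\label{lem.lambert}
Let $\mathbb K$ be a field, and let $y\in\mathbb K(t)$ be non-zero with $\ord y\geq1$. Then
\[
L(y):=\sum_{i\geq0}\frac{yt^i}{1-yt^i}=\sum_{j\geq1}\frac{y^j}{1-t^j}\in\mathbb K[[t]]
\]
is not a rational function.
\end{lemma}

\begin{proof}
Suppose that $L(y)$ is rational. Take $n$ large and put $w=yt^n$, so that $\deg w\geq0$. Implied constants below depend only on $y$. The function
\begin{equation}\label{eq.shift}
L(w)=L(y)-\sum_{i=0}^{n-1}\frac{yt^i}{1-yt^i}
\end{equation}
is rational. Its degree is bounded above independently of $n$, since the summands have degree $0$ for all large $i$.

Consider the partial fraction expansion
\[
H(X)=\frac{\prod_{l=1}^n(t^l-X)}{\prod_{i=0}^n(1-t^iX)}=\sum_{i=0}^n\frac{A_i}{1-t^iX},\qquad
A_i=\frac{\prod_{l=1}^n(t^l-t^{-i})}{\prod_{0\leq l\leq n,\,l\neq i}(1-t^{l-i})}.
\]
Up to sign and a power of $t$, the coefficient $A_i$ is the product of Gaussian binomial coefficients $\binom{n+i}{i}_t\binom ni_t$. So it is a Laurent polynomial. The displayed formula also shows that $\deg A_i\leq n(n+1)/2$.

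Put $J=\sum_{j\geq1}H(t^j)w^j$. We have $H(t^j)=0$ for $1\leq j\leq n$, and $\ord H(t^j)=n(n+1)/2$ for $j>n$. Hence $J\neq0$ and
\begin{equation}\label{eq.order}
\ord J=\tfrac12n(n+1)+(n+1)\ord w\geq\tfrac32n^2.
\end{equation}
On the other hand, the partial fractions give
\[
J=\sum_{i=0}^nA_i\Bigl(w^{-i}L(w)-\sum_{j=1}^i\frac{w^{j-i}}{1-t^j}\Bigr).
\]
So $J$ is rational, with $\deg J\leq n^2/2+O(n)$.

Write $y=f/g$ with $f,g\in\mathbb K[t]$, and let $Q_0$ be a denominator of $L(y)$. Set
\[
Q=Q_0f^n\prod_{i=0}^{n-1}(g-ft^i)\prod_{n/2<j\leq n}(1-t^j).
\]
Every positive integer up to $n$ has a multiple in $(n/2,n]$. Together with \eqref{eq.shift}, this shows that $QJ$ is a non-zero Laurent polynomial. Therefore
\[
\ord J\leq\ord(QJ)\leq\deg Q+\deg J\leq\bigl(\tfrac12+\tfrac38+\tfrac12\bigr)n^2+O(n).
\]
Since $11/8<3/2$, this contradicts \eqref{eq.order}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.product}]
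The Cayley graph of $F_2$ for $\{a,b,c\}^{\pm1}$ is a tree of blocks as in Section \ref{subsec.trees}, with $P=\langle a\rangle$ and $w_1=b$. Each block is a ladder. Side $0$ consists of $a$-edges, side $1$ consists of $c$-edges, and the rungs are $b$-edges. Let $|h|$ denote length in this graph.

For $h\in F_2$, list the lengths of its crossings of the form $(0,a^m,0)$ as $m_1\geq m_2\geq\cdots$, followed by zeros. Let $\beta(h)$ be the sum of $|m|$ over all its other crossings $(i,a^m,j)$. We claim that, for $j\geq0$,
\begin{equation}\label{eq.fiber}
|hz^q|_T\leq|h|+j\quad\Longleftrightarrow\quad|q|\leq K_j(h):=\beta(h)+j+\sum_{1\leq i\leq j/2}(m_i-2)_+,
\end{equation}
where $x_+=\max\{x,0\}$.

First consider a $T$-word for $hz^q$ of length at most $|h|+j$, and project it to a path in $F_2$. Each crossing of $h$ between opposite sides of a ladder uses a letter $b^{\pm1}$. A crossing $(0,a^m,0)$ either stays on side $0$, using at least $|m|$ letters $a^{\pm1}$, or uses at least two letters $b^{\pm1}$. In the second case the path has at least $|m|+2$ edges in that ladder, so this case occurs at most $j/2$ times. The number of letters $a^{\pm1},b^{\pm1}$ is therefore at least
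\[
|h|-\beta(h)-\sum_{i\leq j/2}(m_i-2)_+.
\]
These letters do not change the exponent of $z$, and each other letter changes it by at most one. Hence $|q|\leq K_j(h)$.

Conversely, take a geodesic for $h$ with $\beta(h)$ edges labeled $c^{\pm1}$. For each $i\leq j/2$ with $m_i>2$, reroute the corresponding crossing along side $1$, at a cost of two letters. Each $c$-edge may now contribute $-1$, $0$ or $1$ to the exponent of $z$, and the unused length may be spent on $z^{\pm1}$. This realizes every $q$ with $|q|\leq K_j(h)$, and proves \eqref{eq.fiber}.

Since $|hz^q|_T\geq|h|$, it follows that
\[
\sum_{q\in\Z}t^{|hz^q|_T}=t^{|h|}\Bigl(\sigma+2\beta(h)+2\sum_{i\geq1}(m_i-2)_+t^{2i}\Bigr),\qquad\sigma:=\frac{1+t}{1-t}.
\]
Let $n_k(h)=\#\{i:m_i\geq k\}$. Then
\[
\sum_{i\geq1}(m_i-2)_+t^{2i}=\sum_{k\geq3}\sum_{i=1}^{n_k(h)}t^{2i}=\frac{t^2}{1-t^2}\sum_{k\geq3}\bigl(1-t^{2n_k(h)}\bigr).
\]
Summing over $h$, we obtain
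\begin{equation}\label{eq.sumfibers}
\calG_T=\sigma Z+2Z'+\frac{2t^2}{1-t^2}\sum_{k\geq3}(Z-Z^{(k)}),
\end{equation}
where $Z=\sum_ht^{|h|}$, $Z'=\sum_h\beta(h)t^{|h|}$ and $Z^{(k)}=\sum_ht^{|h|+2n_k(h)}$.

All three series are computed by Lemma \ref{lem.tree}. The matrix for $Z^{(k)}$ is
\[
\begin{pmatrix}\sigma-2(1+t)t^k&t\sigma\\ t\sigma&\sigma\end{pmatrix},
\]
and the matrix for $Z$ is obtained by deleting the term in $t^k$. We find
\[
Z=\frac{(1+t)^2}{D},\qquad Z^{(k)}=\frac{(1+t)(1+t-2t^k)}{D+4t^{k+1}},\qquad
Z-Z^{(k)}=\frac{2(1+t)(1-t)^2t^k}{D(D+4t^{k+1})}.
\]
For the weight $s^{\beta(h)}t^{|h|}$, the matrix is $\left(\begin{smallmatrix}\sigma(t)&t\sigma(st)\\t\sigma(st)&\sigma(st)\end{smallmatrix}\right)$. Differentiating at $s=1$ gives $Z'=2t(1+2t)/D^2$. Substituting in \eqref{eq.sumfibers} proves \eqref{eq.product}.

The last term of \eqref{eq.product} equals $-t(1-t)D^{-1}L(-4t^4/D)$. By Lemma \ref{lem.lambert} with $\mathbb K=\mathbb F_3$, its reduction modulo $3$ is irrational. The other two terms have rational reductions.
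\end{proof}

\subsection{Comparing two lengths in a free product}\label{subsec.layers}

Let $T$ be a generating set of a group $P$, and let $T_1,T_2\subset T$ be symmetric subsets. Set $|p|_{T_i}=\infty$ for $p\notin\langle T_i\rangle$, and put
\[
\varepsilon_i(p)=\min\{2,|p|_{T_i}-|p|_T\}.
\]
For a function $\varepsilon:P\to\{0,1,2\}$, let
\[
\Phi[\varepsilon]=\sum_{p\in P}t^{|p|_T}\,\frac{t^{\varepsilon(p)}-t^2}{1-t^2}.
\]
We write $\Phi_i=\Phi[\varepsilon_i]$ and $N=\Phi[\max\{\varepsilon_1,\varepsilon_2\}]$. If neither $\varepsilon_i$ takes the value $1$, then $N$ counts the elements with $|p|_{T_1}=|p|_{T_2}=|p|_T$.

Two simple sets can have an intersection with a complicated generating function, as is familiar from Flajolet's work on ambiguous languages \cite{flajolet}. The next proposition puts such an intersection into a single growth series.

\begin{proposition}\label{prop.layers}
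The group $P*F_3$ has a generating set $S$, of growth rate at least $5$, such that
\begin{equation}\label{eq.layers}
\frac1{\calG_S}=\frac1{\calG_T}+\frac{1-t}{1+t}\left(\frac1{\Phi_1}+\frac1{\Phi_2}+\frac{(1-t)^2}{1-t^2N}\right)-3.
\end{equation}
\end{proposition}

\begin{proof}
Build a graph $Y$ with four layers $P\times\{i\}$, for $0\leq i\leq3$. Layer $0$ has the edges given by $T$. Layers $1$ and $2$ have the edges given by $T_1$ and $T_2$, and layer $3$ has no edges. For every $p$, add rungs joining each of $(p,1),(p,2)$ to each of $(p,0),(p,3)$.

Let $S=S_Y$. It contains the basis $w_1,w_2,w_1^{-1}w_3$ of $F_3$, so its growth rate is at least $5$.

A path from $(1,i)$ to $(p,j)$ has at least $|p|_T$ edges that are not rungs, and this bound can be attained by visiting layer $0$. The parity of the number of rungs is determined by $i$ and $j$. Hence the numbers $d_Y((1,i),(p,j))-|p|_T$ form the matrix
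\[
\begin{pmatrix}
0&1&1&2\\
1&\varepsilon_1&2&1+\varepsilon_1\\
1&2&\varepsilon_2&1+\varepsilon_2\\
2&1+\varepsilon_1&1+\varepsilon_2&2+\min\{\varepsilon_1,\varepsilon_2\}
\end{pmatrix},
\]
where $\varepsilon_i=\varepsilon_i(p)$. The one exception is the last entry, which is $0$ when $p=1$.

Give a crossing of length $m$ the weight $t^m$. Consider the column vectors
\[
v_0=(1,t,t,t^2)^\top,\quad v_1=(0,1,0,t)^\top,\quad v_2=(0,0,1,t)^\top,\quad v_3=(0,0,0,1)^\top.
\]
Using $t^{\min\{\varepsilon_1,\varepsilon_2\}}=t^{\varepsilon_1}+t^{\varepsilon_2}-t^{\max\{\varepsilon_1,\varepsilon_2\}}$, we can write the matrix of Lemma \ref{lem.tree} as
\[
M=\calG_T\,v_0v_0^\top+(1-t^2)\bigl(\Phi_1v_1v_1^\top+\Phi_2v_2v_2^\top+(1-t^2N)v_3v_3^\top\bigr).
\]
The $v_i$ form a basis, and $\one=v_0+(1-t)(v_1+v_2)+(1-t)^2v_3$. Therefore
\[
\one^\top M^{-1}\one=\frac1{\calG_T}+\frac1{1-t^2}\left(\frac{(1-t)^2}{\Phi_1}+\frac{(1-t)^2}{\Phi_2}+\frac{(1-t)^4}{1-t^2N}\right).
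\]
Lemma \ref{lem.tree} now gives \eqref{eq.layers}.
\end{proof}

\section{Proof of the main theorems}\label{sec.proofs}

\subsection{Rationality}

\begin{proof}[Proof of Theorem \ref{thm.rh}]
Take the automaton of Proposition \ref{prop.automaton}, with initial state $v_0$. Form its transfer matrix
\[
M(\bt)_{vv'}=\sum_{e:v\to v'}\ \sum_{p\in E_e}\bt^{\psi_e(p)}.
\]
By Lemma \ref{lem.sum}, the entries converge on $(0,1)^k$ to rational functions. Paths starting at $v_0$, together with the words they read, are in bijection with $\G$. Hence
\[
\sum_{g\in\G}t_1^{|g|_{S_1}}\cdots t_k^{|g|_{S_k}}=\sum_{n\geq0}\bigl(M(\bt)^n\one\bigr)_{v_0}.
\]
The left side converges when all the $t_i$ are small and positive. Every state is reachable from $v_0$, so all entries of $\sum_nM(\bt)^n$ converge for these $\bt$. Thus $I-M(\bt)$ is invertible, and our series agrees on an open set with the rational function $\bigl((I-M(\bt))^{-1}\one\bigr)_{v_0}$.
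\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.rates}]
By Fatou's lemma, the poles of a rational series with integer coefficients are reciprocals of algebraic integers. For an infinite group with rational growth series, the radius of convergence is a pole. This gives the first statement.

Fujiwara and Sela \cite[Sec.~2]{FS} show the following. A sequence of generating sets of $F_r$ with bounded growth rates has a subsequence converging to a marked limit group, and along it the growth rates converge to the growth rate of that marked group. Limit groups are hyperbolic relative to abelian subgroups \cite{dahmani}. So the second statement follows from the first.
\end{proof}

\subsection{The classification}

\begin{proof}[Proof of Theorem \ref{thm.raag}]
Theorem \ref{thm.rh} gives $(2)\Rightarrow(1)$, and the Kurosh subgroup theorem gives $(2)\Rightarrow(3)$.

Suppose that (2) fails. Then the defining graph is not a disjoint union of complete graphs, so it has distinct non-adjacent vertices $a,b$ with a common neighbor $z$. They generate a subgroup $P\cong F_2\times\Z$, so (3) fails. We show that (1) fails too.

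Call the vertices other than $a,b,z$ \emph{outer}. With $T$ as in Proposition \ref{prop.product}, let
\[
S=T\cup\{v^{\pm1},v^{\pm2},v^{\pm3}:v\text{ outer}\}.
\]
Killing the outer vertices retracts $A$ onto $P$, so $|p|_S=|p|_T$ for $p\in P$. We claim that
\begin{equation}\label{eq.congruence}
\calG_S\equiv\calG_T\pmod3.
\end{equation}
A rational series with integer coefficients has a rational reduction modulo $3$. So the claim and Proposition \ref{prop.product} finish the proof.

We use the normal form theorem for graph products \cite{green}. Any product of \emph{syllables} $v^k$ can be brought to a reduced expression by three moves: swapping neighboring syllables whose vertices are adjacent, merging neighboring syllables with the same vertex, and deleting trivial syllables. Reduced expressions for the same element differ only by swaps. Whether a product of non-trivial syllables is reduced depends only on its sequence of vertices.

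Let $\pi$ be the permutation of $\Z$ that satisfies $\pi(-k)=-\pi(k)$ and cyclically permutes each triple $\{3j+1,3j+2,3j+3\}$, for $j\geq0$. Define $\Pi:A\to A$ by applying $\pi$ to the exponent of every outer syllable in a reduced expression. Then $\Pi$ is well defined, $\Pi^3$ is the identity, and the fixed set of $\Pi$ is $P$. It suffices to prove $|\Pi(g)|_S\leq|g|_S$ for all $g$. For then $\Pi$ preserves each sphere and splits its part outside $P$ into orbits of size three, which gives \eqref{eq.congruence}.

The length $|g|_S$ is the least value of the cost
\[
\sum_{i=0}^r|p_i|_T+\sum_{i=1}^r\lceil|k_i|/3\rceil
\]
over all expressions $g=p_0v_1^{k_1}p_1\cdots v_r^{k_r}p_r$ with $p_i\in P$ and $v_i$ outer. Among the expressions of least cost, choose one with $r$ minimal. In particular, every $k_i$ is non-zero. Write each $p_i$ as a product of syllables in $a,b,z$, and reduce the resulting expression for $g$.

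No two outer syllables are merged during this reduction. Otherwise, consider the first such merge, say of $v_i^{k_i}$ and $v_j^{k_j}$. The earlier moves are valid for all values of $k_1,\dots,k_r$. So we could replace $(k_i,k_j)$ by $(k_i+k_j,0)$ in the original expression without changing $g$. This would decrease $r$ without increasing the cost.

The same moves therefore reduce $p_0v_1^{\pi(k_1)}p_1\cdots v_r^{\pi(k_r)}p_r$ to a reduced expression for $\Pi(g)$. Since $\pi$ preserves $\lceil|k|/3\rceil$, we conclude that $|\Pi(g)|_S\leq|g|_S$.
\end{proof}

\subsection{Free products}

The negative half of Theorem \ref{thm.special} comes from a more general statement.

\begin{proposition}\label{prop.stable}
Let $\G$ be finitely generated and contain a subgroup $F\times\langle z\rangle\cong F_2\times\Z$. Suppose that $z$ has infinite order in some virtually abelian quotient of $\G$. Then $\G*F_3$ is not pan-rational.
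\end{proposition}

\begin{proof}
The quotient acts properly by isometries on a Euclidean space, with a finite-index subgroup acting by translations. Let $\G$ act through this quotient, and fix a generating set $S_0$ of $\G$. After replacing $z$ by a power, we may assume that it acts as a translation of length $\tau>0$, and that each element of $S_0$ moves the origin by at most $\tau$. The image of $F$ is virtually abelian, so $F$ contains a free subgroup $\langle a,b\rangle$ of rank two that acts trivially. Put
\begin{gather*}
T=S_0\cup\bigl(\{gz^q:g\in\langle a,b\rangle,\ |g|_{\{a,b\}^{\pm1}}\leq6,\ |q|\leq1\}\smallsetminus\{1\}\bigr),\\
T_1=\{az,b^2z\}^{\pm1},\qquad T_2=\{a^2z,bz\}^{\pm1}.
\end{gather*}
Every element of $T$ moves the origin by at most $\tau$. Hence $|gz^q|_T\geq|q|$ for $g\in\langle a,b\rangle$.

The group $\langle T_i\rangle$ is free on the two displayed elements. Consider a reduced word in this basis. If all its letters have the same sign, then it is a $T$-geodesic, so $\varepsilon_i=0$. If it has both signs and length at least three, then some three consecutive letters have both signs. Their product lies in $T$, so $\varepsilon_i=2$. Only finitely many words fall under neither case. It follows that $\Phi_i$ differs from $2/(1-2t)-1$ by a rational function, so $\Phi_i$ is rational.

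Now consider the elements $gz^q$ that are positive words in both bases. Here $g$ must be a positive word in $a^2$ and $b^2$. If it has $m$ factors $a^2$ and $n$ factors $b^2$, the remaining condition is $q=2m+n=m+2n$. Thus $m=n$ and $q=3n$. Counting these elements and their inverses, we see that $N$ differs by a rational function from
\[
1+2\sum_{n\geq1}\binom{2n}{n}t^{3n}=\frac2{\sqrt{1-4t^3}}-1.
\]
So $N$ is irrational.

If $\calG_T$ is rational, then Proposition \ref{prop.layers} gives an irrational growth series for $\G*F_3$. If $\calG_T$ is irrational, use $S=T\cup\{w_1,w_2,w_3\}^{\pm1}$ instead. For this set $1/\calG_S=1/\calG_T+(1-5t)/(1+t)-1$, so $\calG_S$ is irrational.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.special}]
Suppose that $\G$ contains no $F_2\times\Z$. Then it is hyperbolic relative to virtually abelian subgroups. For virtually compact special groups this is a theorem of Genevois \cite{genevois}. For Coxeter groups, Caprace \cite{caprace} proves it provided that any two commuting infinite standard parabolic subgroups generate a virtually abelian group. His condition holds here, since a Coxeter group either is virtually abelian or contains $F_2$. The group $\G*F_3$ is hyperbolic relative to the same subgroups, so Theorem \ref{thm.rh} applies.

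Conversely, suppose that $F\times\langle z\rangle\cong F_2\times\Z$ lies in $\G$. Coxeter groups are virtually special \cite{HW}, and cyclic subgroups of virtually special groups are virtual retracts \cite{minasyan}. So in both cases $\G$ has a finite-index normal subgroup $\G_0$ such that a power of $z$ has infinite order in $\G_0/[\G_0,\G_0]$. Apply Proposition \ref{prop.stable} with the quotient $\G/[\G_0,\G_0]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.transcendental}]
Let $P=\langle a,b\rangle\times\langle x,y\rangle\cong F_2\times\Z^2$. We apply Proposition \ref{prop.layers} with
\[
T_1=\{a,b\}^{\pm1},\qquad T_2=\{ax,by\}^{\pm1},\qquad T=T_1\cup T_2.
\]
For $g\in F_2$, let $|g|$ be the length of its reduced word. Let $\alpha_\pm$ and $\beta_\pm$ count the letters $a^{\pm1}$ and $b^{\pm1}$ in that word.

A $T$-word projecting to $g$ has $\alpha_++m$ letters over $a$ and $\alpha_-+m$ letters over $a^{-1}$, for some $m\geq0$. The possible exponents of $x$ are then the integers in $[-\alpha_--m,\alpha_++m]$. The same holds independently for $b$ and $y$. Therefore
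\[
|gx^iy^j|_T=|g|+2\operatorname{dist}(i,[-\alpha_-,\alpha_+])+2\operatorname{dist}(j,[-\beta_-,\beta_+]).
\]
Writing $\kappa=(1+t^2)/(1-t^2)$, we get
\[
\calG_T(t)=\sum_{g\in F_2}t^{|g|}(\alpha_++\alpha_-+\kappa)(\beta_++\beta_-+\kappa).
\]
This series converges for $|t|<1/3$. It is rational, since it is obtained by differentiation from the rational series $\sum_gu^{\alpha_++\alpha_-}v^{\beta_++\beta_-}$.

We have $\varepsilon_i=0$ on $\langle T_i\rangle$ and $\varepsilon_i=2$ elsewhere. So $\Phi_1=\Phi_2=(1+t)/(1-3t)$. Also, $N$ counts the reduced words in $[F_2,F_2]$, which are the non-backtracking walks from $0$ to $0$ in $\Z^2$. The cogrowth formula of Grigorchuk \cite{grigorchuk} states that
\begin{equation}\label{eq.cogrowth}
N(t)=\frac{1-t^2}{1+3t^2}\,W\Bigl(\frac t{1+3t^2}\Bigr),
\end{equation}
where $W$ counts all walks from $0$ to $0$ by length. Here
\[
W(u)=\sum_{n\geq0}\binom{2n}{n}^2u^{2n}=\frac2\pi\mathbf K(4u),\qquad
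\mathbf K(k)=\int_0^{\pi/2}\frac{d\theta}{\sqrt{1-k^2\sin^2\theta}}.
\]
By a theorem of Schneider \cite{schneider}, $\mathbf K(k)/\pi$ is transcendental for every algebraic $k\in(0,1)$. Hence $N(t)$ is transcendental for every algebraic $t\in(0,1/3)$.

Let $\rho\in(0,1/5]$ be the radius of convergence of the series $\calG_S$ in \eqref{eq.layers}. Sphere sizes are submultiplicative, so the sphere of radius $n$ has at least $\rho^{-n}$ elements. Thus $\calG_S(t)\to\infty$ as $t\nearrow\rho$. On $[0,1/5]$ we have $N\leq\Phi_1\leq3$, so the right side of \eqref{eq.layers} is continuous there. It therefore vanishes at $\rho$. If $\rho$ were algebraic, this equation would make $N(\rho)$ algebraic. So the growth rate $1/\rho$ is transcendental.

For the second statement, repeat the construction with $y=1$, so that $P=F_2\times\Z$. The last factor in the formula for $\calG_T$ disappears, and $\calG_T,\Phi_1,\Phi_2$ remain rational. In \eqref{eq.cogrowth}, the series $W$ now counts closed walks on $\Z$ with the four steps $1,-1,0,0$. Thus $W(u)=(1-4u)^{-1/2}$ and
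\[
N(t)=\frac{1-t^2}{\sqrt{(1+3t^2)(1-t)(1-3t)}}.
\]
This has degree two over $\Q(t)$. By \eqref{eq.layers}, $\calG_S$ generates the same field as $N$ over $\Q(t)$.
\end{proof}

\end{document}
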